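\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\oW}{\overline W}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The additive divisor problem in almost all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Matom\"aki--Radziwi{\l\l} theorem for shifted convolutions of divisor functions. Fix $k,l\ge1$, $a\ne0$ and $\varepsilon>0$. If $\exp((\log X)^\varepsilon)\le H\le X$, then for almost all $x\in[X,2X]$,
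\[
 \frac1H\sum_{x<n\le x+H}d_k(n)d_l(n+a)=(C+o(1))(\log X)^{k+l-2},
\]
where $C$ is the constant of the additive divisor problem. The shift is not averaged, and the error term saves a power of $\log X$. We also obtain the conjectured asymptotic for the correlation of four divisor functions at $n$, $n+a$, $n+h$, $n+h+b$, for fixed $a,b$ and almost all $h\le H$.
\end{abstract}
\maketitle

\section{Introduction}

How long must an interval be before an arithmetic function shows its mean value on it? For real bounded multiplicative functions, Matom\"aki and Radziwi{\l\l} \cite{MR} proved that any length tending to infinity suffices for almost all intervals. For the $k$-fold divisor function $d_k$, Sun \cite{Sun} located the transition at
\[
 D_k(X)=(\log X)^{k\log k-k+1}.
\]
Both proofs rest on the factorisation of a Dirichlet polynomial. In this paper we study the same question for $d_k(n)d_l(n+a)$, whose Dirichlet polynomial does not factorise.

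Throughout, $X\to\infty$, $L=\log X$, $e(t)=e^{2\pi it}$, and $n\sim N$ means $N<n\le2N$. For positive integers $\mathbf k=(k_1,\dots,k_t)$ and distinct integers $\mathbf h=(h_1,\dots,h_t)$, put $\kappa=\sum_i(k_i-1)$ and
\[
 C_{\mathbf k}(\mathbf h)=\prod_{i=1}^t\frac1{(k_i-1)!}\cdot
 \prod_p\Big(1-\frac1p\Big)^{\kappa}\int_{\Z_p}\prod_{i=1}^t d_{k_i}\big(p^{v_p(u+h_i)}\big)\,du .
\]
The conjectured mean value of $\prod_i d_{k_i}(n+h_i)$ over $n\sim X$ is $C_{\mathbf k}(\mathbf h)L^\kappa$, and $C_{\mathbf k}(\mathbf h)\gg_{\mathbf k}1$.

For $t=2$ this conjecture was recently proved by Walsh \cite{Wa26}, using the dilation graphs of \cite{OAgraph}. Much less is known in short intervals. When $k=l=2$, spectral methods give the asymptotic in all intervals of length $X^{2/3+\varepsilon}$ \cite{DI}, and in almost all intervals of length $X^{1/2+\varepsilon}$ \cite{IM}. For general $k$ and $l$, Pliego, Sun and Wang \cite{PSW} treat almost all very short intervals, but, like Matom\"aki, Radziwi{\l\l} and Tao \cite{MRT19}, they need to average over the shift. We know of no earlier result for a fixed shift in intervals of length $X^\varepsilon$, even for $d_2(n)d_2(n+1)$.

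\begin{theorem}[Short intervals]\label{main}
Fix integers $k,l\ge1$ and $a\ne0$, and let $\varepsilon>0$. There is $\eta>0$ such that, uniformly for $\exp(L^\varepsilon)\le H\le X$,
\[
 \frac1X\int_X^{2X}\Big|\frac1H\sum_{x<n\le x+H}d_k(n)d_l(n+a)-C_{(k,l)}(0,a)L^{k+l-2}\Big|\,dx\ll L^{k+l-2-\eta}.
\]
In particular, the expected asymptotic holds for all $x\in[X,2X]$ outside a set of measure $O(XL^{-\eta/2})$.
\end{theorem}

The case $H=X$ is the long-interval asymptotic of \cite{Wa26}, which our proof does not use. Our main estimate is uniform under additive twists. It therefore also gives correlations of order four in which a single shift is averaged.

\begin{theorem}[Quadruple correlations]\label{four}
Fix positive integers $\mathbf k=(k_1,\dots,k_4)$ and nonzero integers $a,b$, and let $\varepsilon>0$. Write $\mathbf h=(0,a,h,h+b)$. There is $\eta>0$ such that, uniformly for $\exp(L^\varepsilon)\le H\le X$,
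\[
 \frac1H\sum_{h\le H}\Big|\frac1X\sum_{n\sim X}\prod_{i=1}^4d_{k_i}(n+h_i)-C_{\mathbf k}(\mathbf h)L^{\kappa}\Big|\ll L^{\kappa-\eta},
\]
where the values of $h$ for which $\mathbf h$ has a repeated entry are omitted.
\end{theorem}

Both theorems rely on the zero-free half-plane for Dirichlet $L$-functions proved in \cite{OAqrh}. The analogy with \cite{Sun} suggests that the true threshold in Theorem \ref{main} is about $D_k(X)D_l(X)$. We do not reach this polylogarithmic scale.

The proof has two main ingredients: a comparison theorem for a divisibility graph with slowly varying weights, and a structure theorem for local frequencies with polynomial losses. We describe them in Section \ref{outline}. Section \ref{deduction} reduces the theorems to a bilinear estimate, which is proved in Section \ref{proof}.

\section{Proof ingredients and outline}\label{outline}

By duality, Theorem \ref{main} concerns sums $\sum\psi(n)f(n)g(n+a)$, where $\psi$ is an arbitrary function varying on the scale $H$. After removing atypical integers and subtracting a model, we may assume that $f$ and $g$ contain several prime variables, and that $g$ has mean zero in long progressions. Since $d_k$ is concentrated on a sparse set, we must save an arbitrary power of $L$.

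The first ingredient replaces a divisibility condition $p\mid t$ by its probability $1/p$. This strategy is due to Tao \cite{Tao}. Helfgott and Radziwi{\l\l} \cite{HR} implemented it with traces, and Pilatte \cite{Pi23} introduced non-backtracking operators into the problem. From \cite{OAgraph,OAchowla} we take the idea of multiplying by many small primes, so that the graph has degree a large power of $L$. We combine this with the Cauchy--Schwarz step of K\'atai \cite{Ka}, applied to one much larger prime. Only that prime is compared with its model, so it is enough to count walks with at most two coincidences, in the manner of Broder and Shamir \cite{BS}. The conclusion is that $g$ correlates with a linear phase $e(\xi_Iu)$ on many short blocks $I$.

In the long-interval problem, the relevant frequencies are close to rationals with small denominators. Here $\psi$ is arbitrary, and so are the $\xi_I$. This is a real obstruction: if $g$ is locally a linear phase, then $\overline{g(n)}g(n+1)$ is locally constant. We must therefore prove a form of local Fourier uniformity, for correlations smaller than any power of $1/L$.

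The second ingredient shows that $\xi_I\approx b/q+T/u$ on many blocks. We follow the scheme of Matom\"aki, Radziwi{\l\l} and Tao \cite{MRT20}, Walsh \cite{Wa23} and Pilatte \cite{Pi26}: lift the frequencies to larger scales, find a rational approximation there, and descend by expansion as in \cite{Wa23}. The bounds in those papers are too weak for our purpose. We track an operator norm through the lifts, instead of a density, and show that each lift costs only a small additive error.

\section{Deduction of the main results from a bilinear estimate}\label{deduction}

We may assume that $\varepsilon\le1/2$. Let $k_*$ be the largest divisor order that occurs, and put
\[
 H_0=\exp(L^{\varepsilon}),\quad z=\exp(L^{\varepsilon/2}),\quad M_1=\exp(L^{\varepsilon/8}),\quad M=\exp(L^{\varepsilon/10}),\quad C_0=k_*^5+1 .
\]
Implied constants may depend on all fixed parameters. The symbol $\E$ denotes an average, and arithmetic functions vanish off the positive integers. We write $n=n_{\le z}n_{>z}$ for the splitting of $n$ according to the size of its prime factors, and call $n$ \emph{rough} if $n=n_{>z}$. Let $V=\prod_{p\le z}(1-1/p)$ and $c_k=(VL)^{k-1}/(k-1)!$.

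\begin{lemma}[Prime sums]\label{primes}
Let $\chi$ be a character modulo $q$, with $q,|t|\le X^{20}$. For $M\le y\le X$,
\[
 \sum_{p\le y}\chi(p)p^{it}=\one_{\chi=\chi_0}\int_2^y\frac{u^{it}}{\log u}\,du+O(y^{0.89}).
\]
Hence $\E_{p\sim y}\chi(p)p^{it}\ll y^{-1/10}+\one_{\chi=\chi_0}(1+|t|)^{-1}$ for $M\le y\le X/2$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{OAqrh}, no Dirichlet $L$-function vanishes in $\Re s>7/8$. Thus the logarithmic derivative, less its polar part, is $O(\log(q(2+|\Im s|)))$ in $\Re s\ge0.88$. Apply Perron's formula, move the contour to this line, and sum by parts.
\end{proof}

\begin{lemma}[Upper bounds]\label{henriot}
Let $\mathcal L_1,\dots,\mathcal L_t$, with $t\le4$, be pairwise non-proportional primitive linear polynomials with integer coefficients of size $O(X)$. Let $0\le f_i\le d_{k_*}$ be multiplicative. For $X^{1/2}\le y\le5X$,
\[
 \sum_{m\sim y}\prod_if_i(\mathcal L_i(m))\ll y(\log L)^{O(1)}\prod_i\prod_{p\le X}\Big(1+\frac{f_i(p)-1}p\Big).
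\]
\end{lemma}

This is Henriot's form \cite{He} of the Nair--Tenenbaum bound. The primes dividing the discriminant account for the power of $\log L$.

As in \cite{Wa26}, our model keeps the small primes and averages over the large ones. For rough $m$ let $d_k^*(m)=\min(d_k(m),L^{C_0})$. Let $\mu_k(m)$ be the average of $d_k^*$ over the rough integers in the interval $(e^{j/M_1},e^{(j+1)/M_1}]$, $j\in\Z$, that contains $m$.

\begin{lemma}[Local means]\label{means}
Let $k\le k_*$.
\begin{enumerate}
\item[(i)] For rough $m\in[X/H_0^2,5X]$ one has $\mu_k(m)=c_k(1+O(L^{-1/2}))$.
\item[(ii)] For every character $\chi$ modulo $q\le M_1$ and $X^{1/3}\le y\le X$,
\[
 \sum_{m\le y,\ m\ \mathrm{rough}}(d_k^*-\mu_k)(m)\chi(m)\ll yM_1^{-1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $I$ be the interval containing $m$. By the fundamental lemma of the sieve, every interval of length $y\ge H_0$ contains $Vy(1+O(1/L))$ rough integers. The sum of $d_k$ over the rough integers in $I$ counts $k$-tuples of rough integers with product in $I$.

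The rough integers up to $y\ge z$ have reciprocal sum $O(V\log y)$. Summing first over the largest entry, we see that $O(V^k|I|L^{k-2+\varepsilon})$ tuples have an entry at most $H_0^2$. For the others, cut each variable into intervals of ratio $1+1/H_0$. Their number is
\[
 \big(1+O(1/L)\big)\frac{V^k}{(k-1)!}\int_I\big(\log(t/H_0^{2k})\big)^{k-1}dt .
\]
Finally, the truncation changes the sum by at most $L^{-C_0}\sum_{m\in I}d_k(m)^2\ll|I|L^{-2}$, by Shiu's theorem \cite{Sh}.

(ii) A principal character equals $1$ on the rough integers, so only the last incomplete interval contributes. Let $\chi$ be non-principal. Apart from $O(1+y/z)$ integers, we can write $m=pm'$, where the prime $p>z$ exceeds every prime factor of $m'$. Then $d_k^*(m)$ depends only on $m'$. Summing over $p$ by Lemma \ref{primes} shows that the partial sums of $d_k^*\chi$ and of $\chi$ over rough integers up to $y$ are $O(yL^{C_0+1}z^{-1/10})$. This suffices, since $\mu_k$ is constant on each of $O(LM_1)$ intervals.
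\end{proof}

Fix $A\ge1$, and put $K=\lceil10^8A/\varepsilon\rceil$ and $\sigma=\varepsilon/(100(K+1)^2)$. To each of the $K+2$ pairs
\[
 (\sigma',\sigma'')=(i\sigma,(i+1)\sigma)\quad(1\le i\le K),\qquad(\varepsilon/7,\varepsilon/6),\qquad(\varepsilon/5,\varepsilon/4)
\]
we attach a \emph{range}: the collection of dyadic intervals $(2^j,2^{j+1}]$ contained in $(\exp(L^{\sigma'}),\exp(L^{\sigma''})]$. There are at most $L$ ways to choose one interval from each range.

Call $n$ \emph{typical} if the following conditions hold. In each range, some interval contains a prime factor of $n$, and the first such interval contains exactly one, counted with multiplicity. The quotient $m$ of $n$ by these $K+2$ primes satisfies $m_{\le z}\le H_0$ and $d_{k_*}(m_{\le z})\le L^{C_0}$. Define
\[
 F_k(n)=\one_{n\ \mathrm{typical}}\,d_k(n_{\le z})d_k^*(n_{>z}),\qquad
 F_k^\sharp(n)=\one_{n\ \mathrm{typical}}\,d_k(n_{\le z})\mu_k(n_{>z}).
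\]
Both functions are $O(L^{2C_0})$.

\begin{lemma}[Atypical integers and the main term]\label{model}
Let $t\le4$, let $h_1,\dots,h_t\in[-X/2,2X]$ be distinct, and put $\eta=\sigma/2$. Let $|\psi|\le1$ be supported on $[X,3X]$, with total variation $O(X/H_0)$. Then
\begin{align*}
 \sum_n\psi(n)\prod_id_{k_i}(n+h_i)&=\sum_n\psi(n)\prod_iF_{k_i}(n+h_i)+O(XL^{\kappa-\eta}),\\
 \sum_n\psi(n)\prod_iF^\sharp_{k_i}(n+h_i)&=C_{\mathbf k}(\mathbf h)L^\kappa\int\psi+O(XL^{\kappa-\eta}).
\end{align*}
\end{lemma}

\begin{proof}
Give $n\in[X,3X]$ either of the weights $\prod_id_{k_i}(n+h_i)$ and $\prod_ic_{k_i}d_{k_i}((n+h_i)_{\le z})$. By Lemma \ref{henriot}, the total weight is $\ll XL^\kappa(\log L)^{O(1)}$. We estimate four exceptional sets against this bound.

If $n+h_i$ has no prime factor in some range, Lemma \ref{henriot} saves $L^{-\sigma}$. If $n+h_i=qq'm$, with $q,q'$ primes in the same interval of a range, apply the lemma in the variable $m$. Removing divisors of $qq'$ from the linear forms costs a bounded factor, so we save $\sum1/(qq')\ll L^{-\sigma}$. If $d_{k_*}(n+h_i)>L^{C_0}$, then H\"older's inequality and the fifth moment of $d_{k_*}$ save $L^{-1}$.

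Lastly, an integer with $n_{\le z}>H_0^{1/100}$ has a $z$-smooth divisor in $(H_0^{1/100},zH_0^{1/100}]$. By Rankin's trick this has probability $O(\exp(-L^{\varepsilon/3}))$, both in $[1,5X]$ and in $\prod_{p\le z}\Z_p$. By H\"older's inequality, such integers have negligible weight.

This proves the first formula. With Lemma \ref{means}(i), it also lets us replace $F_k^\sharp(n)$ in the second formula by
\[
 c_kd_k(n_{\le z})=c_k\sum_{m\mid n_{\le z}}d_{k-1}(m),
\]
where $d_0=\one_{\{1\}}$, and then restrict to $m\le H_0^{1/100}$. The product over $i$ becomes a combination of indicators of residue classes, with coefficients of total size at most $H_0^{1/20}$. The sum of $\psi$ over a class modulo $q$ is $q^{-1}\int\psi+O(X/H_0)$. We obtain $\int\psi$ times the mean of the truncated product over $\prod_{p\le z}\Z_p$, and we remove the truncation there as before. The Euler factors with $p>z$ have product $1+O(L/z)$.
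\end{proof}

The following estimate is proved in Section \ref{proof}.

\begin{proposition}[Bilinear estimate]\label{bilinear}
Fix $A\ge1$ and $a\ne0$. Let $\cQ_1,\dots,\cQ_K,\cR,\cP$ be the sets of primes in one interval from each of the ranges above, in that order. Let
\[
 f=\one_{\cP}*\beta',\qquad g=\one_{\cQ_1}*\dots*\one_{\cQ_K}*\one_{\cR}*\beta,
\]
where $|\beta|,|\beta'|\le1$, and $\beta$ vanishes on multiples of the primes in $\cQ_1\cup\dots\cup\cQ_K\cup\cR$. Suppose that, for every residue class $c\bmod q$,
\begin{equation}\label{U}
 \Big|\sum_{m\le y,\ m\equiv c\ (q)}\beta(m)\Big|\le yM_1^{-1/3}\qquad(X^{1/2}\le y\le X).
\end{equation}
Let $|\psi|\le1$ be supported on $[X/2,4X]$, with Lipschitz constant $2/H_0$. Then, for large $X$ and all $\alpha\in\R$,
\[
 \Big|\sum_n\psi(n)e(\alpha n)f(n)g(n+a)\Big|\le XL^{-A}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{bilinear}]
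Take $A=40C_0$, and sort the typical integers by their first interval in each range. This splits each of $F_k$, $F_k^\sharp$ and $F_k-F_k^\sharp$ into at most $L$ pieces. Every piece is $O(L^{2C_0})$ times a function of the form $f$.

A piece of $F_k-F_k^\sharp$ is also $O(L^{2C_0})$ times a function of the form $g$, with
\[
 \beta(m)=\beta_1(m_{\le z})L^{-C_0}(d_k^*-\mu_k)(m_{>z}),
\]
where $|\beta_1|\le1$ is supported on $[1,H_0^2]$. Condition \eqref{U} is trivial for $q>M_1$. For $q\le M_1$ it follows from Lemma \ref{means}(ii), after fixing $m_{\le z}$ and expanding in characters.

Put $B(n)=F_k(n)F_l(n+a)-F_k^\sharp(n)F_l^\sharp(n+a)$. Replacing one factor at a time, and applying Proposition \ref{bilinear} with the shifts $a$ and $-a$, gives
\begin{equation}\label{Bsmall}
 \sum_n\psi(n)e(\alpha n)B(n)\ll XL^{-30C_0}
\end{equation}
for every $\psi$ as in the proposition that is supported on $[2X/3,7X/2]$.

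Let $s(x)$ be the sign of the expression inside the absolute value in Theorem \ref{main}, with $s=0$ outside $[X,2X]$. Apply \eqref{Bsmall} with $\alpha=0$, and Lemma \ref{model}, to $\psi(y)=H^{-1}\int_{y-H}^ys(x)\,dx$. Since $\int\psi=\int s$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
By Lemma \ref{model}, it suffices to replace each of the two pairs of functions $F_{k_i}$ by the corresponding pair of functions $F^\sharp_{k_i}$. Divide the range of $h$ into intervals $\mathcal H$ of length at most $H_0$. Up to negligible boundary terms, we must show that
\begin{equation}\label{avg}
 \sum_{h\in\mathcal H}s_h\sum_{n\in I}B(n)B'(n\pm h)\ll H_0X/L .
\end{equation}
Here $|s_h|\le1$, $I\subset[X,3X]$ is an interval, $B$ is as above for either pair, and $B'\ll L^{4C_0}$.

Let $\widehat B_x(\alpha)$ be the sum of $B(n)e(\alpha n)$ over $I\cap(x,x+H_0]$. By duality, \eqref{Bsmall} gives $\int|\widehat B_x(\alpha)|\,dx\ll H_0XL^{-30C_0}$ for every $\alpha$. The left side of \eqref{avg} equals
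\[
 \frac1{H_0}\int_\R\int_0^1\widehat s(\pm\alpha)\widehat B_x(\alpha)\widehat{B'_x}(-\alpha)\,d\alpha\,dx,
\]
where $\widehat s(\alpha)=\sum s_he(\alpha h)$, and $B'_x$ is the restriction of $B'$ to a suitable interval of length $2H_0$. By Parseval's identity, the $\alpha$ with $|\widehat s(\pm\alpha)|\le H_0L^{-9C_0}$ contribute $O(H_0XL^{-C_0})$. The other $\alpha$ have measure $O(L^{18C_0}/H_0)$, and contribute $O(H_0XL^{-8C_0})$.
\end{proof}

\section{Proof of the bilinear estimate}\label{proof}

Suppose that the sum in Proposition \ref{bilinear} exceeds $XL^{-A}$ in absolute value. Let $(P,2P]$ and $(R,2R]$ be the intervals defining $\cP$ and $\cR$. The letters $p$ and $r$ now run over $\cP$ and $\cR$. We write $F\lessapprox G$ for $|F|\le M^{O(1)}G$. Note that
\[
 L\lessapprox1,\qquad M=R^{o(1)},\qquad R=P^{o(1)},\qquad P=H_0^{o(1)}.
\]

Write $\alpha=a_0/q_0+\alpha'$, with $(a_0,q_0)=1$, $q_0\le H_0^{1/2}$ and $|\alpha'|\le1/(q_0H_0^{1/2})$. We absorb $e(\alpha'n)$ into $\psi$, whose Lipschitz constant is then $O(1/(q_0H_0^{1/2}))$. We also delete from $\cP$ the primes dividing $q_0$, which changes the sum by $O(LX/P)$. With $p\bar p\equiv1\pmod{q_0}$, put
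\[
 \psi_p(t)=\psi(t/p)\,e(a_0\bar pt/q_0).
\]

\subsection{The graph}
Let $J=\lfloor L^{\varepsilon/20}\rfloor$ and $\Delta=J^K$, so that $L^{10^6A}\le\Delta\le M$. Let $\cD_j$ be the set of products of $j$ distinct primes from each $\cQ_i$, and put $\cD=\cD_{J-1}$. All elements of $\cD_J$ are at most $M/(2|a|)$. The elements of $\cD_1$ have bounded ratios, and their reciprocal sum is at most $1$. Put $\gamma=\one_\cR*\beta$ and $g_d(n)=g(n)\one_{(n,d)=1}$. Then $g=\one_{\cD_1}*\gamma$, and $|g|,|\gamma|\le1$.

A \emph{point} is a pair $(d,t)\in\cD\times\Z$, and its \emph{position} is $dt$. A \emph{centre} is an integer $c$ divisible by exactly $J$ primes of each $\cQ_i$. We write $D(c)\in\cD_J$ for the product of these primes. The \emph{$p$-star} with centre $c$ consists of the $\Delta$ points $(d,c/d-ap)$ with $d\mid D(c)$. For fixed $p$ the stars are disjoint. To each star we attach the vector
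\[
 \mathbf e_{p,c}=\Delta^{-1/2}\sum_{(d,t)\ \text{in the star}}\psi_p(t)\one_{(d,t)},\qquad\|\mathbf e_{p,c}\|\le1 .
\]

Consider functions of triples $(d,t,p)$ with $p\mid t$. Let $\mathsf S$ be the operator that sums over $p$, and put $\mathsf N=\mathsf S^*\mathsf S-1$. Thus $\mathsf N$ keeps the point and changes the prime. Let $\mathsf E$ be the matrix whose columns are the $\mathbf e_{p,c}$ with $p\mid c$, each placed in the component of its prime $p$. Define
\[
 \mathbf g(p,c)=\Delta^{1/2}\gamma\Big(\frac c{pD(c)}\Big),\qquad\mathbf G=\mathsf E\mathbf g,\qquad\mathbf v=\mathsf S\mathbf G .
\]
The support condition on $\beta$ gives $\mathbf G(d,t,p)=\psi_p(t)g_d(t/p+a)$. We claim that, with $\Sigma=|\cD|XP$,
\begin{equation}\label{start}
 \langle\mathsf N\mathbf G,\mathbf G\rangle\gg\Sigma L^{-2A},\qquad\|\mathbf g\|^2\ll\Sigma,\qquad\|\mathbf v\|^2\ll L\Sigma,\qquad|\mathbf v|\le L .
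\end{equation}

Every integer in the support of $g$ is coprime to the same proportion, at least $1/2$, of the $d\in\cD$. Hence Cauchy--Schwarz gives
\[
 \sum_{d\in\cD}\sum_m\Big|\sum_p\psi(pm)e(a_0pm/q_0)g_d(pm+a)\Big|^2\gg\Sigma L^{-2A}.
\]
The diagonal terms contribute $O(|\cD|X)$. On putting $t=pp'm$, the terms with $p\ne p'$ sum to $\langle\mathsf N\mathbf G,\mathbf G\rangle$. For the second bound we discard the zero columns of $\mathsf E$. The remaining centres are $c=pDm$ with $m\ll X/\min\cD_1$, and $\Delta|\cD_J|\le|\cD||\cD_1|$. The last two bounds hold because $t$ has at most $L$ prime factors in $\cP$.

Now let $Y=\lceil PM\rceil$, and let $x$ run over the integers in $[1,8XPM]$. In the rest of this subsection and the next two, all vectors and operators are restricted to the \emph{window} of points with position in $(x,x+Y]$. We label such a point by
\[
 \omega=(d,i)\in\cV=\cD\times\{1,\dots,Y\},\qquad i=dt-x .
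\]
Labels with $d\nmid x+i$ give zero rows and columns. Note that $|\cV|\lessapprox P$.

Let $W_p$ be the matrix $\sum_c\mathbf e_{p,c}\mathbf e_{p,c}^*$, summed over all centres, with its diagonal deleted. The entry $W_p(\omega,\omega')$ vanishes unless
\begin{equation}\label{step}
 d\ne d',\qquad i+apd=i'+apd'.
\end{equation}
Entries have absolute value at most $1/\Delta$, and absolute row sums are at most $1$. Let $\mathsf W$ act as $W_p$ on the component $\{\omega:p\mid x+i\}$ of each prime $p$. Then $\mathsf W=\mathsf E\mathsf E^*-\mathsf D$ with $0\le\mathsf D\le1/\Delta$. Finally put
\[
 \oW=\sum_p\frac1pW_p,\qquad\mathsf A_m=\mathsf S\mathsf W(\mathsf N\mathsf W)^{m-1}\mathsf S^*.
\]
We have $\|\mathsf S\|^2,\|\mathsf N\|\le L$ and $-1/\Delta\le\oW\le1$. Since \eqref{step} determines $p$, the entries of $\oW$ and of $\oW^2$ have absolute value at most $1/P$.

\subsection{Counting walks}
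Let $s$ be the least even integer with $\Delta^s\ge P^{100}$. Then $100\le s\le L^{\varepsilon/4}$, $\Delta^s\le P^{101}$ and $L^{5s}\le P^{1/1000}$.

\begin{lemma}[Independence]\label{indep}
Let $w(x)$ be a product of at most $3s$ entries of the matrices $W_p$. Let $|\varphi(x)|\le1$ depend only on the residues of $x$ modulo at most $2s$ primes of $\cP$, and let $\bar\varphi$ be its mean. Then
\[
 \E_xw(x)(\varphi(x)-\bar\varphi)\ll\exp(-L^{0.6\varepsilon}).
\]
\end{lemma}

\begin{proof}
Under \eqref{step}, the entry is $\Delta^{-1}\psi_p(\frac{x+i}d)\overline{\psi_p(\frac{x+i'}{d'})}$ times the indicator that $x+i+apd$ is a centre divisible by $d$ and $d'$. So $w=w_1w_2\Phi$, with all three factors bounded by $1$. Here $w_1$ has Lipschitz constant $O(s/(q_0H_0^{1/2}))$, and $w_2$ has a period at most $q_0M^{6s}$ that is coprime to $\cP$. The function $\Phi$ is determined by which of at most $M$ congruences hold, and there are at most $3s$ of these modulo each prime in $\bigcup\cQ_i$.

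We truncate as in Brun's pure sieve. Expand $\Phi$ as a multilinear polynomial in the indicators of the congruences. A monomial of degree $j$ has coefficient at most $2^j$ in absolute value. Delete the monomials of degree at least $j_0=\lceil L^{0.7\varepsilon}\rceil$. If $n(x)$ congruences hold at $x$, the error there is at most $3^{j_0}\binom{n(x)}{j_0}$. Its mean is at most
\[
 3^{j_0}\big((3s)^{j_0}/j_0!+M^{j_0}/X\big)\ll e^{-j_0}.
\]
Each remaining monomial, multiplied by $w_2(\varphi-\bar\varphi)$, has period at most $q_0\exp(L^{0.9\varepsilon})$, and has mean zero by the Chinese remainder theorem. Freezing $w_1$ on each period, these terms contribute $O(H_0^{-1/3})$ in total.
\end{proof}

\begin{lemma}[Trace estimates]\label{traces}
For $1\le m\le s$,
\[
 \E_x\big(\tr(\mathsf N\mathsf W)^s-\tr\oW^s\big)\ll P^{-0.9},\qquad
 \E_x\big\|\oW(\mathsf A_m-\oW^m)\oW\big\|_{\rm HS}^2\ll P^{-0.9}.
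\]
\end{lemma}

\begin{proof}
Each expression expands into $\exp(O(L^{\varepsilon/2}))$ terms. By Lemma \ref{indep}, we may replace the conditions $p\mid x+i$ by $i\equiv y_p\pmod p$, where the $y_p$ are uniform and independent of each other and of $x$. We fix $x$ and average over the $y_p$.

A \emph{walk} is a sequence $\omega_0,p_1,\omega_1,p_2,\dots$, with $\omega_j=(d_j,i_j)$, whose weight $\prod_jW_{p_j}(\omega_{j-1},\omega_j)$ is nonzero. By \eqref{step}, $i_j-i_{j-1}$ is a nonzero multiple of $p_j$. In a power of $\oW$, the weight is multiplied by $\pi=\prod_j1/p_j$. In $\mathsf A_m$ or $(\mathsf N\mathsf W)^s$, it is multiplied by the indicator $\chi$ that consecutive primes differ and that $i_j\equiv y_{p_j}\pmod{p_j}$ for all $j$.

If $\E\chi\ne0$, then the endpoints of all steps with prime $p$ lie in one class modulo $p$, and $\E\chi$ is the product of $1/p$ over the distinct primes used. We call the part of this class in $[1,Y]$ the \emph{track} of $p$. It has at most $2M$ elements. Two tracks share at most one element, since $Y<P^2$.

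Step $j$ is \emph{new} if $p_j$ has not been used before. Let $Z_j$ be the set of integers
\[
 \frac{h'u-hu'}{h'-h},\qquad |h|,|h'|\le2M,\quad h\ne h',
\]
where $u,u'$ lie on tracks used before step $j$. It contains those tracks, and $|Z_j|\lessapprox1$. A new step is \emph{special} if its track contains an element of $Z_j$ other than $i_{j-1}$. Given the earlier steps, each such element determines $p_j$. Thus, when we sum absolute values step by step, including the factors $1/p$:
\begin{itemize}
\item a new step contributes at most $1$;
\item a step that is not new contributes at most the number of earlier steps;
\item a special step contributes $\lessapprox1/P$.
\end{itemize}
We shall use the bipartite graph that joins each track to its elements. The walk moves in this graph without backtracking, and only a special step can create a cycle.

\emph{The first estimate.} Closed walks with $s$ distinct primes contribute equally to the two traces. In $\tr\oW^s$, a repeated prime costs $1/P$, and closing the walk at another step costs $1/P$. Such walks therefore contribute $\lessapprox|\cV|P^{-2}$.

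In $\tr(\mathsf N\mathsf W)^s$, the walks with at least two special steps contribute $\lessapprox|\cV|(s+1)^sP^{-2}$. Suppose that step $j$ is the only special step. Before it the graph is a tree, so all earlier steps are new. Assume that the track of $p_j$ meets earlier tracks in two further elements $u=i_{j-1}+hp_j$ and $u'=i_{j-1}+h'p_j$. Neither lies on the track of $p_{j-1}$, so
\[
 i_{j-1}=\frac{h'u-hu'}{h'-h}\in Z_{j-1}.
\]
This makes step $j-1$ special, a contradiction.

Hence a walk with at most one special step lies in a graph with at most one cycle. It is closed and cyclically non-backtracking, so it runs around this cycle, at least twice if a prime is repeated. By \eqref{step}, all steps after the first circuit are then determined. These walks contribute at most $s|\cV|\Delta^{-s/2}\le P^{-40}$.

\emph{The second estimate.} The squared norm is $\tr\big(\oW^2(\mathsf A_m-\oW^m)\big)^2$. This is a sum over pairs of walks of length $m$. Each pair carries its two weights, a coefficient of size at most $P^{-2}$, and the factor $(\chi-\pi)(\chi'-\pi')$. The last factor has mean zero if all $2m$ primes are distinct.

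Otherwise we treat its four terms separately. For each, the step-by-step bound is $P^{-2}|\cV|^2(2s+1)^{2s}\le P^{1/100}$, and it suffices to gain a further factor $\lessapprox1/P$. If a repetition involves a walk weighted by $\pi$ or $\pi'$, we sum over that walk last, and the repeated prime gives the gain. If a walk weighted by $\chi$ or $\chi'$ repeats one of its own primes, it has a special step.

In the remaining case the term is $\chi\chi'$, and the two walks share a prime. We regard the tracks of the first walk as earlier tracks for the second. Then the second walk either has a special step, or starts on a track of the first. The latter leaves $\lessapprox1$ starting points instead of $|\cV|$. In both cases we obtain the gain.
\end{proof}

\subsection{Comparison with the averaged graph}
The next lemma passes from a non-backtracking trace to a quadratic form.

\begin{lemma}\label{algebra}
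Let $\mathsf T$ and $\mathsf W=\mathsf E\mathsf E^*-\mathsf D$ be Hermitian $n\times n$ matrices, with $\|\mathsf T\|,\|\mathsf E\|\le1$ and $0\le\mathsf D\le\delta$. Let $s$ be even and $\sqrt\delta\le\mu\le1/2$. Then $\tr(\mathsf T\mathsf W)^s+n\delta^{s/2}\ge0$. If this quantity is less than $\mu^s$, then $\mathsf E^*\mathsf T\mathsf E\le6\mu^{1/4}$.
\end{lemma}

\begin{proof}
Since $-\delta\le\mathsf W\le1$, we have $\mathsf W^2\le(1-\delta)\mathsf W+\delta$. Suppose $\mathsf T\mathsf Wv=\lambda v$ with $\lambda\notin\R$. Both inner products in $\langle\mathsf T\mathsf Wv,\mathsf Wv\rangle=\lambda\langle v,\mathsf Wv\rangle$ are real, so they vanish. Hence $\|\mathsf Wv\|^2\le\delta\|v\|^2$ and $|\lambda|\le\sqrt\delta$. This proves the first claim. Under the hypothesis of the second, $\mathsf T\mathsf W$ has no real eigenvalue $\lambda\ge\mu$.

On the range of $\mathsf W$, the Hermitian form $\mathsf W^{-1}-t\mathsf T$ is then nondegenerate for $0\le t\le1/\mu$. So its negative index is the dimension of the negative spectral subspace of $\mathsf W$. Let $Q$ be the form at $t=1/\mu$. For $v$ in the positive and $w$ in the negative subspace,
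\[
 Q(w)\le-\frac{\|w\|^2}{2\delta},\qquad
 Q(v+w)\le Q(v)+\frac2\mu\|v\|\|w\|-\frac{\|w\|^2}{2\delta}\le Q(v)+2\|v\|^2 .
\]
If $Q(v)<-2\|v\|^2$, the negative index would be too large. Therefore
\[
 \langle\mathsf Tv,v\rangle\le\mu\langle\mathsf W^{-1}v,v\rangle+2\mu\|v\|^2 .
\]
Given a unit vector $y$, write $\mathsf Ey=v+v'$, where $v$ is the component on which $\mathsf W\ge\sqrt\mu$. Then $\langle\mathsf Tv,v\rangle\le3\sqrt\mu$. Also $\|v'\|^2\le\sqrt\mu+\delta$, because $\mathsf E\mathsf E^*\le\mathsf W+\delta$. Thus $\langle\mathsf T\mathsf Ey,\mathsf Ey\rangle\le3\sqrt\mu+2\|v'\|\le6\mu^{1/4}$.
\end{proof}

\begin{lemma}[Comparison]\label{compare}
Let $\theta=\Delta^{-1/10}$, and let $\Pi$ be the spectral projection of $\oW$ onto $[\theta,1]$. For all but a proportion $P^{-1/5}$ of the $x$,
\[
 \mathsf E^*(\mathsf N-\mathsf S^*\Pi\mathsf S)\mathsf E\le L^{-200A}.
\]
\end{lemma}

\begin{proof}
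Put $\mathsf T=\mathsf N-\mathsf S^*\Pi\mathsf S$, so that $\|\mathsf T\|\le2L$. Expanding gives
\[
 \tr(\mathsf T\mathsf W)^s=\tr(\mathsf N\mathsf W)^s+\sum\pm\tr\big(\Pi\mathsf A_{m_1}\Pi\mathsf A_{m_2}\cdots\Pi\mathsf A_{m_j}\big),
\]
with fewer than $2^s$ terms and $m_1+\dots+m_j=s$. The trace of $((1-\Pi)\oW)^s$ has the same expansion, with $\oW^s$ in place of $(\mathsf N\mathsf W)^s$ and $\oW^m$ in place of $\mathsf A_m$. That trace is at most $|\cV|\theta^s\le P^{-8}$.

The rank of $\Pi$ is at most $\theta^{-2}\|\oW\|_{\rm HS}^2\lessapprox1$. So the trace norm of $\Pi(\mathsf A_m-\oW^m)\Pi$ is $\lessapprox\|\oW(\mathsf A_m-\oW^m)\oW\|_{\rm HS}$. We replace the factors one at a time, using $\|\mathsf A_m\|\le L^m$ and Lemma \ref{traces}. This gives $|\E_x\tr(\mathsf T\mathsf W)^s|\le P^{-1/3}$.

Apply Lemma \ref{algebra} to $\mathsf T/(2L)$, with $\delta=1/\Delta$, $\mu=\Delta^{-1/1000}$ and $n\le L|\cV|$. Since $\mu^s\ge P^{-0.101}$, the result follows from Markov's inequality.
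\end{proof}

From now on let $N=10XP$.

\begin{lemma}\label{template}
There is $d\in\cD$ such that $\Gamma(u,p)=p\,g_d(u/p)$ satisfies
\begin{equation}\label{temp}
 \sum_{u\in\Z}\big|\E_p\E_{|j|\le Y}\varkappa(u;p,j)\Gamma(u+j,p)\big|\gtrapprox N .
\end{equation}
Here each function $\varkappa(\cdot\,;p,j)$ is bounded by $1$, is supported on $[N/30,9N/10]$, and has Lipschitz constant $O(H_0^{-1/2})$.
\end{lemma}

\begin{proof}
Each point in the support of $\mathbf G$ lies in $Y$ windows, and each star meets at most $2Y$ windows. An exceptional window in Lemma \ref{compare} contributes at most $L^2|\cV|$ to $\sum_x\langle\mathsf N\mathbf G,\mathbf G\rangle$, so these windows are negligible. Hence \eqref{start} gives $\sum_x\|\Pi\mathbf v\|^2\gg Y\Sigma L^{-2A}$. Since $\oW\ge\theta\Pi-1/\Delta$, it follows that
\[
 \sum_x\sum_p\frac1p\sum_c|\langle\mathbf v,\mathbf e_{p,c}\rangle|^2\ge\sum_x\langle\oW\mathbf v,\mathbf v\rangle\gg\theta Y\Sigma L^{-2A}.
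\]
Write $c=Dm$ with $D=D(c)$. The star consists of the points $(D/b,bm-ap)$ with $b\in\cD_1$ and $b\mid D$. By positivity we may extend the sum to all $D\in\cD_J$ and $m\in\Z$.

Now expand the square. The terms with $b=b'$ contribute at most
\[
 \frac Y\Delta\sum_{d,t}|\mathbf v(d,t)|^2\sum_{b\in\cD_1}\sum_{p:\ b\mid t+ap}\frac1p\ll\frac{YL\Sigma}\Delta,
\]
which is negligible. In the other terms, the sum over $x$ gives the factor $Y-|ap(d-d')|$, where $d=D/b$ and $d'=D/b'$. So for some $D$, some $b\ne b'$ and some $w_p\in[0,1]$,
\begin{equation}\label{form}
 \Big|\sum_{p,m}w_p\overline{\psi_p(t)}\psi_p(t')\,\mathbf v(d,t)\overline{\mathbf v(d',t')}\Big|\gtrapprox XP^2,
 \qquad t=bm-ap,\quad t'=b'm-ap .
\end{equation}

We next show that $q_0\lessapprox1$. The pair $(t,t')$ determines $(p,m)$, and $a(b-b')p=b't-bt'$. Let $\mathsf K(t,t')$ be the coefficient of $\mathbf v(d,t)\overline{\mathbf v(d',t')}$ in \eqref{form}. Two rows of $\mathsf K$ overlap only if $|t_1-t_2|\lessapprox P$. Two applications of Cauchy--Schwarz therefore give
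\[
 \sum_{t_1,t_2,t_1',t_2'}\mathsf K(t_1,t_1')\overline{\mathsf K(t_1,t_2')}\,\overline{\mathsf K(t_2,t_1')}\mathsf K(t_2,t_2')\gtrapprox XP^4 .
\]
The four primes in a term satisfy $p_1+p_4=p_2+p_3$. Once they are fixed, the terms are parametrised by the value of $m$ in the first factor. The summand is a slowly varying function of $m$ times
\[
 e\big(a_0(b'-b)(\bar p_1-\bar p_2-\bar p_3+\bar p_4)m/q_0\big).
\]
Its sum is $O(XPH_0^{-1/2})$ unless the frequency is an integer, and is $O(XP)$ in any case. Hence $\gtrapprox P^3$ triples of primes satisfy
\[
 q_1\mid(p_2+p_3)(p_2-p_1)(p_3-p_1),\qquad q_1=q_0/(q_0,b-b').
\]
The three factors determine the triple, so there are $O(P^3d_3(q_1)/q_1+P^2)$ solutions. Thus $q_0\lessapprox1$.

In \eqref{form}, restrict $p$ to one class modulo $b'$, say $ap=b'i_p-c_0$ with $0\le c_0<b'$ fixed. Put $m=m_0+i_p$, and restrict $m_0$ to one class modulo $q_0$. For suitable classes, \eqref{form} remains valid. Now
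\[
 t'=b'm_0+c_0,\qquad t=bm_0+j_p,\qquad j_p=(b-b')i_p+c_0 .
\]
The $j_p$ are distinct and $O(P)$, and the additive characters modulo $q_0$ no longer depend on $m_0$. Take absolute values for each $m_0$, use $|\mathbf v(d',t')|\le L$, and insert
\[
 \mathbf v(d,t)=\sum_{p'}\psi_{p'}(t)\,g_d\big((t+ap')/p'\big).
\]
Put $u=bm_0$ and $j=j_p+ap'$. The pair $(p',j)$ determines $p$, and its coefficient is a constant times three values of $\psi$ or $\bar\psi$ at linear functions of $u$. Extending the sum to all integers $u$ gives \eqref{temp}.
\end{proof}

\subsection{Local frequencies}
Let $Z=P^{10}$, and call the intervals $(jZ,(j+1)Z]$ \emph{blocks}.

\begin{lemma}\label{local}
There is a set $\mathcal I$ of $\gtrapprox N/Z$ blocks in $[N/40,N]$ with the following property. For each $I\in\mathcal I$ there are $\xi_I\in\R$, numbers $|\lambda_I(p)|\le1$, and a function $|\phi_I|\le1$, supported in $I$ and with Lipschitz constant $1/P$, such that
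\[
 \Re\sum_u\E_p\lambda_I(p)\phi_I(u)e(\xi_Iu)\Gamma(u,p)\gtrapprox Z .
\]
\end{lemma}

\begin{proof}
On each block we may freeze $\varkappa(u;p,j)$ to a value $\varkappa(p,j)$. Let $\Phi(u)$ be the resulting inner average in \eqref{temp}. It is $O(1)$, so $\gtrapprox N/Z$ blocks satisfy $\E_{u\in I}|\Phi(u)|^2\gtrapprox1$. Fix such a block.

For $\xi\in(5Y)^{-1}\Z/\Z$ put
\[
 \widehat\Gamma_u(p,\xi)=\frac1{5Y}\sum_{|j|\le2Y}\Gamma(u+j,p)e(\xi j),\qquad
 \widehat\varkappa(p,\xi)=\frac1{5Y}\sum_{|j|\le Y}\varkappa(p,j)e(-\xi j).
\]
Then $\widehat\Gamma_u\ll1$, and Parseval's identity on $\Z/5Y\Z$ gives
\[
 \E_{|h|\le Y}|\Phi(u+h)|^2\ll\sum_\xi\big|\E_p\widehat\varkappa(p,\xi)\widehat\Gamma_u(p,\xi)\big|^2,\qquad
 \sum_\xi\E_p|\widehat\varkappa(p,\xi)|^2\le1 .
\]
Averaging over $u\in I$, we find $\xi$ and $\lambda$ with $\E_p|\lambda(p)|^2=1$ and $\E_{u\in I}|\E_p\lambda(p)\widehat\Gamma_u(p,\xi)|\gtrapprox1$. The primes with $|\lambda(p)|>M^C$ contribute $O(M^{-C})$. After deleting them and rescaling, we may assume that $|\lambda|\le1$.

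Let $s_u$ be the conjugate phase of $\E_p\lambda(p)\widehat\Gamma_u(p,\xi)$ when $u\in I$ is at distance at least $3Y$ from the ends of $I$, and let $s_u=0$ otherwise. Take
\[
 \phi_I(w)=\frac1{5Y}\sum_{|u-w|\le2Y}s_ue(-\xi u)\qquad(w\in\Z),
\]
and interpolate linearly.
\end{proof}

For a function $\Theta(u,p)$, put $\mathcal C(\Theta)=N^{-1}\sum_u\E_p\Theta(u,p)\Gamma(u,p)$.

\begin{lemma}\label{second}
Let $\Theta$ vanish unless $0<u\le2N$. Suppose that on each block it is, up to $O(1/P)$, a sum of at most two functions $\lambda(p)\phi(u)e(\xi u)$, where $|\lambda|,|\phi|\le1$ and $\phi$ has Lipschitz constant $1/P$ on the block. Then
\[
 |\mathcal C(\Theta)|^2\ll\E_p\frac RN\sum_v\big|\E_r\Theta(rv,p)\big|^2+P^{-1/6}.
\]
\end{lemma}

\begin{proof}
The function $g_d$ is the convolution of $\one_\cR$ with a function bounded by $1$. So Cauchy--Schwarz gives the stated bound with an extra weight $p\one_{p\mid v}$. We must replace this weight by $1$.

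Expand the square and fix $r,r'$. The range of $v$ splits into $O(N/Z)$ intervals $\mathcal J$ on which $rv$ and $r'v$ stay in fixed blocks. On each of them we have to bound sums
\[
 \sum_{v\in\mathcal J}\phi(v)e(\zeta v)\,\E_p\lambda(p)(p\one_{p\mid v}-1),
\]
where $|\lambda|,|\phi|\le1$ and $\phi$ has Lipschitz constant $O(R/P)$. The inner average is $O(L^2)$. Averaging over shifts $h\le P^{1/2}$ bounds this sum by
\[
 \sum_{v\in\mathcal J}|\E_p\lambda(p)f_p(v)|+O(|\mathcal J|P^{-1/3}+P),\qquad
 f_p(v)=\E_he(\zeta h)(p\one_{p\mid v+h}-1).
\]
The function $f_p$ has period $p$, mean zero and mean square $O(P^{1/2})$. Distinct $f_p$ are orthogonal over a common period, so
\[
 \sum_{v\in\mathcal J}|\E_p\lambda(p)f_p(v)|^2\ll|\mathcal J|P^{1/2}/|\cP|+P^4 .
\]
Apply Cauchy--Schwarz and sum over $\mathcal J$.
\end{proof}

\subsection{The structure of the frequencies}
Let $\T=\R/\Z$, and let $\|\cdot\|$ denote the distance to $0$ in $\T$.

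\begin{proposition}\label{structure}
Let $U\subset[N/40,N]$ be a union of blocks, let $\xi:U\to\T$ be constant on each block, and let $1/P\le\rho\lessapprox1/P$. Suppose that
\begin{equation}\label{relations}
 \E_{r,r'}\operatorname{meas}\big\{v:rv,r'v\in U,\ \|r\xi(rv)-r'\xi(r'v)\|\le\rho R\big\}\gtrapprox N/R .
\end{equation}
Then there are integers $b$ and $1\le q\lessapprox1$, and a real number $|T|\le N^4$, such that
\[
 \|\xi(u)-b/q-T/u\|\lessapprox1/P
\]
throughout each of $\gtrapprox N/Z$ blocks of $U$.
\end{proposition}

We begin with a selection lemma. Put $\rho_i=4\rho R^{-i}$. Given sets $\Lambda_r\subset\T$, a \emph{line of direction $r$} is a set $\{\alpha\in\T:r\alpha=\lambda\}$ with $\lambda\in\Lambda_r$. Lines of the same direction are disjoint, and lines of different directions share at most one point. Each line lies in a coset of the finite group generated by the fractions $1/r$, and we treat these cosets separately.

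\begin{lemma}[Selection]\label{select}
Let $0\le i\le L$, and let each $\Lambda_r$ be a Borel set covered by $R^{1+i/20}$ arcs of length $5\rho_i$. One can order the lines in each coset, and let each line choose one of its points, so that:
\begin{enumerate}
\item[(i)] the later lines that meet a given line away from its chosen point have at most $R^{1/2}$ directions;
\item[(ii)] each point lies on at most $R^{1/2}+1$ lines that did not choose it.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that every nonempty finite family of lines contains a line $\ell$, with a point $w\in\ell$, such that the other members meeting $\ell\setminus\{w\}$ have at most $R^{1/2}$ directions. Removing such lines one at a time proves (i). Applying (i) to the earliest of the lines in (ii) proves (ii).

Suppose that the claim fails, and put $t=10+\lfloor i/3\rfloor$. Fix a line $\ell_1$ in the family and a point $w_0\in\ell_1$. We can successively choose lines $\ell_2,\dots,\ell_{t+1}$ and points $w_j\in\ell_j\cap\ell_{j+1}$, with $w_j\ne w_{j-1}$, so that the directions $r_1,\dots,r_{t+1}$ are distinct. At least $(R^{1/2}-t)^t$ sequences of directions arise.

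The point $r_{t+1}w_t$ lies in $\Lambda_{r_{t+1}}$. It differs from $r_{t+1}w_0$ by a fraction with exact denominator $r_1\cdots r_t$. Two such fractions with different denominators are at distance at least $(2R)^{-2t}>5\rho_i$. So $r_{t+1}$ and the arc containing $r_{t+1}w_t$ determine the set $\{r_1,\dots,r_t\}$. Hence
\[
 (R^{1/2}-t)^t\le R^{2+i/20}\,t!,
\]
which is false because $t=R^{o(1)}$.
\end{proof}

The choices depend only on which lines of a finite coset are present. They can therefore be made measurably, also when the $\Lambda_r$ depend on a parameter.

\begin{proof}[Proof of Proposition \ref{structure}]
Give $\R_{>0}\times\T$ Lebesgue measure. The maps $\pi_r(u,\alpha)=(u/r,r\alpha)$ commute and have Jacobian $1$. We write $\pi_{r*}\phi$ for the sum of $\phi$ over preimages under $\pi_r$. Let
\[
 E_0=\{(u,\alpha):u\in U,\ \|\alpha-\xi(u)\|\le2\rho\}.
\]
Each $\pi_r$ is injective on $E_0$. By \eqref{relations}, there is $\delta\in(0,1]$ with $\delta\gtrapprox1$ and $\|\E_r\pi_{r*}\one_{E_0}\|_2^2\ge\delta\|\one_{E_0}\|_2^2$. Put
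\[
 m=\lceil\log N/\log R\rceil,\qquad n=60m,\qquad\tau=\delta/(4n),
\]
so that $n\le L$ and $\tau\gtrapprox1$. Define
\[
 E_{i+1}=\{w:\pi_rw\in E_i\text{ for at least }\tau|\cR|\text{ primes }r\}.
\]

\textbf{Covering.} Call an interval $[u_0,u_0(1+1/N)]$ a \emph{cell}. We claim that, for $i\le n$, the second coordinates of the points of $E_i$ over any cell are covered by $N_i=2(20/\tau)^i$ arcs of length $\rho_i$. This is clear for $i=0$. Note that $N_i\le R^{1+i/20}$.

Given a cell $\mathcal J$, take the arcs covering $E_i$ over $\mathcal J/r$, extend each by $2\rho_i$ at both ends, and call their union $\Lambda_r$. Let $\mathcal O$ be the $\rho_{i+1}$-neighbourhood of the second coordinates of $E_{i+1}$ over $\mathcal J$. Each point of $\mathcal O$ lies on at least $\tau|\cR|$ lines. By Lemma \ref{select}(ii), at least $\tau|\cR|/2$ of them choose it. The points chosen in direction $r$ have measure $|\Lambda_r|/r\le5N_i\rho_{i+1}$. Hence $|\mathcal O|\le10N_i\rho_{i+1}/\tau$, which proves the claim for $i+1$.

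\textbf{Lifting.} Put $\delta_i=\delta-2i\tau$, which is positive for $i\le n$. We show by induction that there are a nonzero $\phi\ge0$ in $L^2$, supported on $E_i$, and sets $S_r$ on which $\pi_r$ is injective, such that
\begin{equation}\label{norm}
 \big\|\E_r\pi_{r*}(\phi\one_{S_r})\big\|_2^2\ge\delta_i\|\phi\|_2^2 .
\end{equation}
This holds for $i=0$. Assume it for some $i<n$, with $\|\phi\|_2=1$.

For $r\ne r'$, the pairs $(v,v')$ with $\pi_{r'}v=\pi_rv'$ are exactly the pairs $(\pi_rw,\pi_{r'}w)$, each arising from one $w$. So \eqref{norm} gives
\begin{equation}\label{pairs}
 \delta_i\le\frac1{|\cR|}+\frac1{|\cR|^2}\sum_{r\ne r'}\int(\phi\one_{S_{r'}})(\pi_rw)\,(\phi\one_{S_r})(\pi_{r'}w)\,dw .
\end{equation}
For each $u$, apply Lemma \ref{select} with $\Lambda_r=\{\alpha:(u/r,\alpha)\in E_i\}$. Let $S_r'$ be the set of $(u,\alpha)$ chosen in direction $r$. Then $\pi_r:S_r'\to E_i$ is a measure-preserving bijection.

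Give the line $\pi_r^{-1}(v)$ the weight $\phi(v)$. Join two lines if they meet at a point $w$ where their term in \eqref{pairs} is nonzero. Since $\pi_r$ is injective on $S_r$, each line has at most one neighbour in each direction. Call an edge \emph{bad} unless both of its lines choose their common point.

By Lemma \ref{select}, each line has at most $3R^{1/2}$ bad edges to later lines. It has at most $|\cR|$ edges to earlier lines. By Cauchy--Schwarz, the sum over bad edges of the product of the two weights is at most $(3R^{1/2}|\cR|)^{1/2}$ times the sum of the squared weights. Integrated over the cosets and over $u$, the latter sum equals $|\cR|$. So the bad edges contribute at most $4R^{1/4}|\cR|^{-1/2}\le\tau/2$ to \eqref{pairs}.

It follows that $\phi'(w)=\E_r\phi(\pi_rw)\one_{S_r'}(w)$ satisfies $\|\phi'\|_2^2\ge\delta_i-\tau$. Outside $E_{i+1}$ we have $\phi'(w)^2\le\tau\,\E_r\phi(\pi_rw)^2\one_{S_r'}(w)$. Hence $\phi''=\phi'\one_{E_{i+1}}$ satisfies $\|\phi''\|_2^2\ge\delta_{i+1}$. Finally,
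\[
 \big\|\E_r\pi_{r*}(\phi''\one_{S_r'})\big\|_2\ge\big\langle\E_r\pi_{r*}(\phi''\one_{S_r'}),\phi\big\rangle=\|\phi''\|_2^2\ge\delta_{i+1}^{1/2}\|\phi''\|_2 .
\]
This completes the induction. In particular, $E_n$ contains a point $(y,\alpha)$.

\textbf{A rational approximation.} Descending $2m$ levels, we find at least $(\tau|\cR|)^{2m}/(2m)!\ge N^{2-o(1)}$ integers $h\in[R^{2m},(2R)^{2m}]$ with $(y/h,h\alpha)\in E_{n-2m}$. These points lie over $O(mN)$ cells, and $N_{n-2m}=N^{o(1)}$. So two of them share a cell and an arc. It follows that
\[
 \alpha=\frac{b_0}q+\frac Ty,\qquad(b_0,q)=1,\qquad q\le N^3,\qquad|T|\le y\rho_{n-2m}\le N^4,
\]
where we used $y\le N(2R)^n$.

\textbf{Descent.} Give the group $\R_{>0}\times(\Z/q\Z)^\times$ the product of $du/u$ and the uniform probability measure. Consider the points $(y/h,hb_0)$, where $h$ is a product of $n-i$ primes of $\cR$ not dividing $q$, and $(y/h,h\alpha)\in E_i$. Let $B_i$ be their $N^{-6}$-neighbourhood in the variable $\log u$. Then $|B_n|\ge N^{-9}$.

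Each point of $B_{i+1}$ is sent into $B_i$ by at least $\tau|\cR|/2$ of the translations $(u,b)\mapsto(u/r,rb)$ with $r\nmid q$. By Plancherel's theorem,
\[
 \tau|B_{i+1}|\ll\sum_{\chi\bmod q}\int_\R\big|\E_r\chi(r)r^{it}\big|\,\big|\widehat{\one_{B_{i+1}}}(t,\chi)\widehat{\one_{B_i}}(t,\chi)\big|\,dt .
\]
The set $B_i$ is a union of intervals of logarithmic length at least $N^{-6}$. So a translation by at most $N^{-10}$ changes $\one_{B_i}$ by $O(N^{-4}|B_i|)$ in squared norm, and the frequencies $|t|>N^{10}$ carry no more than that. For the other frequencies we use Lemma \ref{primes}, together with $|\widehat{\one_{B_{i+1}}}|\le|B_{i+1}|$ in the principal term. This gives
\[
 \tau|B_{i+1}|\ll R^{-1/10}|B_{i+1}|^{1/2}|B_i|^{1/2}+|B_{i+1}||B_i|^{1/2}.
\]
Thus $|B_i|\ge\min(c\tau^2,R^{1/6}|B_{i+1}|)$ for a constant $c>0$. Since $R^{n/6}\ge N^{10}$, we conclude that $|B_0|\gtrapprox1$.

Discard the points of $B_0$ for which $u$ is within $1$ of an end of a block. Every remaining point satisfies
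\begin{equation}\label{near}
 u\in U,\qquad\|\xi(u)-b/q-T/u\|\le3\rho .
\end{equation}
For fixed $u$ this allows at most $1+6q\rho$ values of $b$. Hence $\varphi(q)\lessapprox1+q\rho$, and so $q\lessapprox1$.

Now fix $b$ so that \eqref{near} holds on a proportion $\gtrapprox1$ of each of $\gtrapprox N/Z$ blocks. If $T/u$ varies by $\Xi>0$ across a block, then \eqref{near} holds on a proportion $O(\rho+\rho/\Xi)$ of it. Therefore $\Xi\lessapprox\rho$ on these blocks, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bilinear}]
For $\mathcal I'\subset\mathcal I$ put
\[
 \Theta_{\mathcal I'}(u,p)=\sum_{I\in\mathcal I'}\lambda_I(p)\phi_I(u)e(\xi_Iu).
\]
By Lemma \ref{local}, $|\mathcal C(\Theta_{\mathcal I'})|\gtrapprox1$ whenever $|\mathcal I'|\gtrapprox N/Z$. Lemma \ref{second} then gives a prime $p$ with
\[
 \E_{r,r'}\sum_v\Theta_{\mathcal I}(rv,p)\overline{\Theta_{\mathcal I}(r'v,p)}\gtrapprox N/R .
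\]
On an interval $\mathcal J$ where $rv\in I$ and $r'v\in I'$, partial summation bounds the inner sum by $O\big((1+|\mathcal J|R/P)/\|r\xi_I-r'\xi_{I'}\|\big)$. Hence \eqref{relations} holds with $\rho=M^C/P$ for a large constant $C$. Let $b,q,T$ and the set $\mathcal I'$ of blocks be given by Proposition \ref{structure}, and write $|\mathcal C(\Theta_{\mathcal I'})|\ge M^{-C_1}$.

For $I\in\mathcal I'$, change $\xi_I$ by an integer so that $(\xi_I-b/q)u-T\log u$ has derivative $\lessapprox1/P$ on $I$. Then
\[
 \Theta_{\mathcal I'}(u,p)=e(bu/q)\,h_p(u),\qquad h_p(u)=e(T\log u)\Phi_p(u),
\]
where $|\Phi_p|\le1$ is supported on $[N/40,N]$ and has Lipschitz constant $\lessapprox1/P$. Let $\varpi$ be a smooth probability density on $[-1,1]$, let $\nu=q^{-1}M^{-C_1-1}$, and put
\[
 h_p^0(u)=\int\varpi(y)h_p(ue^{\nu y})\,dy,\qquad h_p^1=h_p-h_p^0 .
\]

\textbf{Low frequencies.} The function $h_p^0$ has derivative $O(1/(\nu N))$. In $\mathcal C(e(bu/q)h_p^0)$, fix $p$ and the prime variables of $g_d$, and split the variable of $\beta$ into classes modulo $q$. Partial summation and \eqref{U} give the bound $O(q\nu^{-1}M_1^{-1/3})$, which is smaller than any power of $1/M$.

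\textbf{High frequencies.} It follows that $|\mathcal C(e(bu/q)h_p^1)|\gg M^{-C_1}$. Lemma \ref{second} applies, because $h_p^0$ is constant on each block up to $O(1/P)$. In its conclusion, fix $p$ and the class of $v$ modulo $q$. The function $e(-T\log u)h_p^1(u)$ has Lipschitz constant $\lessapprox1/P$, so the sum over $v$ may be replaced by an integral. For some integer $b'$ we obtain
\[
 M^{-2C_1}\ll\int_0^\infty\big|\E_re(b'r/q)h_p^1(rv)\big|^2\frac{dv}v
 \ll\int_\R\big|\E_re(b'r/q)r^{it}\big|^2\min(1,\nu|t|)^2\,|\widetilde h_p(t)|^2\,dt,
\]
where $\widetilde h_p(t)=\int h_p(u)u^{-it}\,du/u$.

We have $\int|\widetilde h_p|^2\ll1$. Since $|uh_p'(u)|\ll N^4$, the range $|t|>N^{10}$ contributes $O(N^{-12})$. In the remaining range, expand $e(b'r/q)$ in characters and apply Lemma \ref{primes}. The result is
\[
 M^{-2C_1}\ll q^2(\nu+R^{-1/10})^2+N^{-12}\ll M^{-2C_1-2}.
\]
This is false for large $X$, and the proposition is proved.
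\end{proof}

\begin{thebibliography}{99}
\bibitem{BS} A. Broder and E. Shamir, \emph{On the second eigenvalue of random regular graphs}, Proc. 28th FOCS (1987), 286--294.
\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{An additive divisor problem}, J. London Math. Soc. (2) 26 (1982), 1--14.
\bibitem{HR} H. A. Helfgott and M. Radziwi{\l\l}, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.
\bibitem{He} K. Henriot, \emph{Nair--Tenenbaum bounds uniform with respect to the discriminant}, Math. Proc. Cambridge Philos. Soc. 152 (2012), 405--424; erratum, 157 (2014), 375--377.
\bibitem{IM} A. Ivi\'c and Y. Motohashi, \emph{On some estimates involving the binary additive divisor problem}, Quart. J. Math. Oxford (2) 46 (1995), 471--483.
\bibitem{Ka} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986), 223--225.
\bibitem{MR} K. Matom\"aki and M. Radziwi{\l\l}, \emph{Multiplicative functions in short intervals}, Ann. of Math. (2) 183 (2016), 1015--1056.
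\bibitem{MRT19} K. Matom\"aki, M. Radziwi{\l\l} and T. Tao, \emph{Correlations of the von Mangoldt and higher divisor functions II: divisor correlations in short ranges}, Math. Ann. 374 (2019), 793--840.
\bibitem{MRT20} K. Matom\"aki, M. Radziwi{\l\l} and T. Tao, \emph{Fourier uniformity of bounded multiplicative functions in short intervals on average}, Invent. Math. 220 (2020), 1--58.
\bibitem{OAchowla} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint (2026), github.com/openai/math.
\bibitem{OAqrh} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026), github.com/openai/math.
\bibitem{OAgraph} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint (2026), github.com/openai/math.
\bibitem{Pi23} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.
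\bibitem{Pi26} C. Pilatte, \emph{Improved bounds for the Fourier uniformity conjecture}, arXiv:2604.26564.
\bibitem{PSW} J. Pliego, Y.-C. Sun and M. Wang, \emph{Local divisor correlations in almost all short intervals}, arXiv:2503.02962.
\bibitem{Sh} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980), 161--170.
\bibitem{Sun} Y.-C. Sun, \emph{The critical-window profile for the $k$-fold divisor function in almost all short intervals}, arXiv preprint (2024).
\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.
\bibitem{Wa23} M. N. Walsh, \emph{Stability under scaling in the local phases of multiplicative functions}, arXiv preprint (2023).
\bibitem{Wa26} M. N. Walsh, \emph{Shifted convolutions of divisor functions}, arXiv:2610.40439.
\end{thebibliography}
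\end{document}
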